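\documentclass[11pt,a4paper,reqno]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\cn}{div}
\DeclareMathOperator{\RE}{Re}
\def\xR{\mathbb{R}}
\def\xN{\mathbb{N}}
\def\eps{\varepsilon}
\def\va{\varphi}
\def\mez{\frac{1}{2}}
\def\jx{\langle x\rangle}
\def\W{\mathcal{W}}
\def\K{\mathcal{K}}

\title{Nonexistence of three-dimensional solitary\\ capillary waves on deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a three-dimensional, infinitely deep liquid whose free surface moves under the sole
action of surface tension. We prove that it carries no solitary wave decaying like
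$|x|^{-1-\eps}$, whatever the amplitude and the slope. The result is local at infinity, so that
it also excludes waveless flows past bodies or vortices, although such flows exist for the
linearized equations. Without any rate of decay, we exclude solitary waves in $H^1$ whose slope
is less than $2-2/\sqrt3$. The proofs combine the multiplier technique, a Pohozaev identity, an
observation of the far field along two lines, and a unique continuation argument from infinity.
\end{abstract}

\section{Introduction}

Consider an incompressible liquid of infinite depth, in irrotational motion below a free surface
$\{y=\eta(t,x)\}$, where $x=(x_1,x_2)\in\xR^2$. We neglect gravity and keep surface tension, with
coefficient $\sigma>0$. If $\phi$ denotes the velocity potential, the energy is
$$
\mez\iint_{y<\eta}|\nabla_{x,y}\phi|^2\,dxdy+\sigma\int\big(\sqrt{1+|\nabla\eta|^2}-1\big)\,dx.
$$
A solitary wave is a motion which is steady in a uniformly moving frame and dies out in every
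direction. We study the following question: do solitary capillary waves exist? More generally, can
a bounded disturbance travel at constant speed through such a liquid and leave no wake?

\subsection{The equations}

We write $\partial_j=\partial_{x_j}$, $\nabla=(\partial_1,\partial_2)$,
$\Delta=\partial_1^2+\partial_2^2$, $\jx=\sqrt{1+|x|^2}$ and $J=\sqrt{1+|\nabla\eta|^2}$.
A wave travelling with speed $c\neq0$ along the $x_1$-axis satisfies
\begin{alignat}{2}
&\Delta_{x,y}\phi=0 &&\text{in the fluid},\label{e1}\\
&\partial_y\phi-\nabla\eta\cdot\nabla\phi=-c\,\partial_1\eta &&\text{on }y=\eta,\label{e2}\\
&-c\,\partial_1\phi+\mez|\nabla_{x,y}\phi|^2=\sigma\cn\Big(\frac{\nabla\eta}{J}\Big)\qquad
&&\text{on }y=\eta.\label{e3}
\end{alignat}
All solutions are assumed to be smooth up to the free surface. Taking $\sigma/c^2$ as the unit of
length and $\sigma/c$ as the unit of potential, we assume in all computations that $c=\sigma=1$.

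Set $\psi(x)=\phi(x,\eta(x))$ and denote by $G(\eta)\psi$ the left-hand side of \eqref{e2}, so that
$G(\eta)$ is the Dirichlet to Neumann operator. The boundary conditions then read
\begin{equation}\label{CSZ}
G(\eta)\psi=-\partial_1\eta,\qquad \mathcal N=\partial_1\psi+\cn\Big(\frac{\nabla\eta}{J}\Big),
\end{equation}
where, the derivatives of $\phi$ being evaluated at $y=\eta$,
\begin{equation}\label{defN}
\mathcal N=\mez|\nabla_{x,y}\phi|^2-(\partial_y\phi)G(\eta)\psi
=\mez|\nabla\psi|^2-\mez J^2(\partial_y\phi)^2.
\end{equation}

Our main result uses the equations only outside a bounded region.

\begin{defi}
A steady wave near infinity consists of a number $R>0$, a function $\eta>-R$ defined for $|x|>R$,
and a harmonic function $\phi$ defined in
$$
\Omega_R=\{\,|x|>R,\ y<\eta(x)\,\}\cup\{\,y<-R\,\},
$$
such that \eqref{e2} and \eqref{e3} hold for $|x|>R$.
\end{defi}

\subsection{Nonexistence of solitary waves}

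For two-dimensional fluids the question is understood. There is no solitary wave on deep water under
gravity alone (Hur~\cite{Hur12} for algebraic decay, Ifrim and Tataru~\cite{IT} in general), and none
under surface tension alone, in infinite depth~\cite{IT} or in finite depth~\cite{IPTT}. With constant
vorticity, solitary capillary waves do exist~\cite{HLTZ}. The nonexistence proofs use conformal
mappings and do not extend to three dimensions.

For three-dimensional fluids, solitary waves exist when both gravity and surface tension are present,
see Groves and Sun~\cite{GS} for finite depth and Buffoni, Groves and Wahl\'en~\cite{BGW} for infinite
depth. Under gravity alone, Craig~\cite{Craig} excluded waves of one sign, and Lokharu and
Nilsson~\cite{LN} recently removed the sign condition by means of an anisotropic integral identity.
Integral and asymptotic properties in deep water were obtained by Hur~\cite{Hur15} and, when gravity is
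present, by Wheeler~\cite{Wheeler}. Under surface tension alone, the only nonexistence result on deep
water known to us concerns small and well localized waves. It follows from the scattering theorem of
Germain, Masmoudi and Shatah~\cite{GMS}. We prove that no smallness is needed.

\begin{theo}\label{T1}
Let $\sigma>0$ and $c\neq0$. Consider a steady wave near infinity such that, for some $\eps>0$ and $C>0$,
\begin{equation}\label{decay}
|\eta(x)|+|\nabla\eta(x)|\le C|x|^{-1-\eps},\qquad
|\nabla_{x,y}\phi(x,y)|\le C(|x|+|y|)^{-1-\eps}.
\end{equation}
Then $\eta=0$ and $\phi$ is constant. In particular, there is no nontrivial solitary capillary wave
on deep water satisfying \eqref{decay}.
\end{theo}

For waves of moderate slope one can dispense with a rate of decay.

\begin{theo}\label{T2}
Let $\sigma>0$ and $c\neq0$. Consider a solution of \eqref{e1}--\eqref{e3} in
$\Omega=\{x\in\xR^2,\ y<\eta(x)\}$ with $\eta\in H^1(\xR^2)$, $\nabla\psi\in L^2(\xR^2)$ and
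$\nabla_{x,y}\phi\in L^2(\Omega)$. If
$$
\|\nabla\eta\|_{L^\infty}<2-\frac{2}{\sqrt3}=0.845\ldots,
$$
then $\eta=0$ and $\phi$ is constant.
\end{theo}

We make three comments on these statements.

$(i)$ Theorem~\ref{T1} assumes nothing about the region $\{|x|\le R,\ y\ge -R\}$. The surface may
overhang there, and the region may contain solid bodies, bubbles or vorticity. Thus every steady
disturbance which sets the outer fluid in motion produces a wake that violates \eqref{decay}.

$(ii)$ The rate $|x|^{-1}$ is the borderline for square integrability on $\xR^2$. For comparison,
\cite{Wheeler} assumes $\eta=O(|x|^{-2-\eps})$ and $\nabla\eta=O(|x|^{-3-\eps})$. Our two theorems
do not cover $H^1$ waves which are steep and at the same time fail to satisfy \eqref{decay}.

$(iii)$ Theorem~\ref{T1} is false for the linearized conditions $\partial_y\phi=-\partial_1\eta$,
$-\partial_1\phi=\Delta\eta$ on $y=0$. Indeed, for $x\ne0$ they are satisfied by
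$$
\phi=-\partial_1w,\quad \eta=\partial_yw\arrowvert_{y=0}=\partial_1^2|x|^{-3},\quad\text{where}\quad
w=(\partial_y^3-\partial_1^2)\partial_y(|x|^2+y^2)^{-1/2}.
$$
The proof must therefore use the precise form of the nonlinear terms, even though they are very small
at infinity.

\subsection{Strategy of the proof and main identity}

For Theorem~\ref{T2} we follow the method introduced by Alazard~\cite{Alazard} for the observability of gravity waves in a
tank. There, the multiplier $x\cdot\nabla$, a Pohozaev identity for $G(\eta)$ and computations going back
to Benjamin and Olver~\cite{BO} yield an exact identity for the nonlinear equations. If the slope is
below an explicit threshold, this identity bounds the energy by an integral along the curves where the
surface meets the vertical walls. For a solitary wave there is no wall, and the same multipliers give
Theorem~\ref{T2}.

For Theorem~\ref{T1}, which has no condition on the slope, we look for an identity to which the core of the wave does not
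contribute. We use as multipliers the linear steady
waves $e^{-ix\cdot\xi+|\xi|y}$, where $\xi$ belongs to the curve
$$
\Gamma=\{\,\xi\neq0\,:\,|\xi|^3=\xi_1^2\,\}.
$$
This gives one exact identity for each $\xi\in\Gamma$ (Proposition~\ref{P:main}). In the absence of gravity,
$\Gamma$ reaches the origin, and we expand the identity as $\xi\to0$. Every bounded region contributes
a power series in $|\xi|^{1/2}$. On the other hand, unless the wave decays faster than every power, the
vertical velocity of the surface is asymptotic to a nonzero function $b$, homogeneous of integer degree.
This tail produces a logarithm, which no power series can cancel. Its coefficient must vanish, and this reads
\begin{equation}\label{obs}
\mathscr B:=\int_\xR\big[b(x_1,1)^2+b(x_1,-1)^2\big]\,dx_1=0.
\end{equation}
In other words, the far field is observed along its lines of contact with two vertical walls parallel to the
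motion, and the observation is zero. Hence $b=0$ and the wave decays faster than every power. We then
show that it decays exponentially, which a nonzero harmonic function in a half-space cannot do.

Several tools come from elsewhere. Exponential multipliers are used for water waves by Ablowitz, Fokas
and Musslimani~\cite{AFM}. Gravejat~\cite{Gravejat} and Mari\c s~\cite{Maris} excluded supersonic waves for
Schr\"odinger equations by letting $\xi\to0$ along the characteristic set. They use the leading term of the
expansion, whereas we need the first logarithmic term, whose order is not known in advance. The gain of
decay by division by the symbol goes back to Agmon~\cite{Agmon}, and the subtraction of a Taylor
polynomial in Lemma~\ref{L:Poisson} is as in Sawyer~\cite{Sawyer}.

\subsection*{Organization of the paper}
Section~\ref{S:2} contains the Pohozaev identity and the proof of Theorem~\ref{T2}. The main identity
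is derived in Section~\ref{S:3} and \eqref{obs} is proved in Section~\ref{S:4}. Section~\ref{S:5}
completes the proof of Theorem~\ref{T1}.

\section{Pohozaev identity}\label{S:2}

In this section we prove Theorem~\ref{T2}. We start from a localized form of the identity in
\cite[Section 3]{Alazard}.

\begin{lemm}\label{L:Poh}
Let $Z$ be a smooth compactly supported vector field on $\overline\Omega$, with horizontal and vertical
traces $a\in\xR^2$ and $a'\in\xR$ on the free surface. With $v=\nabla_{x,y}\phi$, there holds
$$
\iint_\Omega\Big[v\cdot(v\cdot\nabla_{x,y})Z-\mez|v|^2\cn_{x,y}Z\Big]dxdy
=\int\big[(a\cdot\nabla\psi)G(\eta)\psi-(a'-a\cdot\nabla\eta)\mathcal N\big]dx.
$$
\end{lemm}
\begin{proof}
The integrand on the left is the divergence of $(Z\cdot v)v-\mez|v|^2Z$. The flux of this field through the
surface has density $(Z\cdot v)G(\eta)\psi-\mez|v|^2(a'-a\cdot\nabla\eta)$. On the surface one has
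$Z\cdot v=a\cdot\nabla\psi+(a'-a\cdot\nabla\eta)\partial_y\phi$, and we conclude with \eqref{defN}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Set
\begin{gather*}
K_h=\mez\iint_\Omega|\nabla\phi|^2,\quad K_v=\mez\iint_\Omega(\partial_y\phi)^2,\quad K=K_h+K_v,\\
I=\int\eta\,\partial_1\psi,\quad S=\int(J-1),\quad S'=\int\frac{|\nabla\eta|^2}{J}.
\end{gather*}
Let $\chi_r=\chi(|x|/r)\chi((\eta-y)/r)$, where $\chi\in C_0^\infty(\xR)$ equals $1$ near $0$. By the Sobolev and
trace inequalities, after subtracting a constant we have $\phi\in L^6(\Omega)$ and $\psi\in L^4(\xR^2)$.
Multiply \eqref{e1} by $\chi_r\phi$, use \eqref{CSZ} and integrate by parts. By H\"older's inequality the
terms containing derivatives of $\chi_r$ tend to $0$ as $r\to\infty$. This gives $I=2K$.

Now apply Lemma~\ref{L:Poh} to $\chi_r$ times the fields $(0,y-\eta)$, $(0,y)$ and $(x,0)$, and use \eqref{CSZ}.
For the last field, notice that
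\begin{align*}
\int\big[(a\cdot\nabla\eta)\partial_1\psi-(a\cdot\nabla\psi)\partial_1\eta\big]
&=\int\eta\,\big[\partial_2\psi\,\partial_1a_2-\partial_1\psi\,\partial_2a_2\big],\\
\int(a\cdot\nabla\eta)\cn\Big(\frac{\nabla\eta}{J}\Big)
&=\int\Big[(J-1)\cn a-\frac1J\sum_{i,j}\partial_ia_j\,\partial_i\eta\,\partial_j\eta\Big].
\end{align*}
Letting $r\to\infty$, we obtain by dominated convergence
\begin{gather}
K_v-K_h=\iint_\Omega(\partial_y\phi)\nabla\eta\cdot\nabla\phi,\label{p1}\\
K_v-K_h=-I+S',\qquad -2K_v=-I+2S-S'.\label{p2}
\end{gather}
Since $I=2K$, \eqref{p2} implies that
\begin{equation}\label{p3}
2S=3K,\qquad 2K_h=2S-S'=\int\frac{(J-1)^2}{J}
\end{equation}
(for the first relation see also \cite{Hur15}). Set $B=\|\nabla\eta\|_{L^\infty}$ and $J_0=\sqrt{1+B^2}$.
By \eqref{p1},
$$
(K_v-K_h)^2\le4B^2K_vK_h=B^2\big(K^2-(K_v-K_h)^2\big),
$$
so that $2K_h\ge(1-B/J_0)K$. By \eqref{p3}, $2K_h\le\frac32(1-1/J_0)K$. If $K\ne0$ we deduce that
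$3-2B\le J_0$, that is $B\ge2-2/\sqrt3$. Hence $K=0$, and then $S=0$.
\end{proof}

\section{The main identity}\label{S:3}

From now on we work under the assumptions of Theorem~\ref{T1}.

\subsection{Reduction to a half-space}

All derivatives of $\eta$ and of $\nabla_{x,y}\phi$ are bounded for $|x|\ge R+1$. Indeed, $\nabla\eta$ and the
left-hand side of \eqref{e3} are bounded, so the De Giorgi--Nash estimate for the differentiated equation
bounds $\eta$ in $C^{1,\alpha}$ on small discs, uniformly in their position. The Schauder estimate for the
conormal problem \eqref{e1}--\eqref{e2} then bounds $\nabla_{x,y}\phi$ in $C^{0,\alpha}$. Each further
application of the Schauder estimates to \eqref{e3} and to \eqref{e1}--\eqref{e2} gains one derivative
(see \cite{GT,Lieberman}).

Fix a smooth function $\chi(y)$ equal to $1$ near $0$ and to $0$ for $y\le-1$. Let $\zeta\in C^\infty(\xR^2)$
coincide with $\eta$ for large $|x|$ and satisfy $\|\chi'\|_{L^\infty}\|\zeta\|_{L^\infty}\le1/2$. Set
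$\rho=y+\chi(y)\zeta(x)$. Let $\va$ be a smooth function on $\{y\le0\}$ which coincides with
$\phi(x,\rho(x,y))$ outside a compact set. Choose $H\ge1$ such that this set lies in $\{y>-H\}$, and put
$$
\mathcal S=\xR^2\times[-H,0],\qquad U=\nabla_{x,y}\va\arrowvert_{\mathcal S}.
$$
We now write $\psi=\va(\cdot,0)$ and $J=\sqrt{1+|\nabla\zeta|^2}$, which changes nothing for large $|x|$.
On unit cubes one has the interpolation inequality
\begin{equation}\label{interp}
\|\partial^\alpha u\|_{L^\infty}\le C_n\|u\|_{L^\infty}^{1-|\alpha|/n}\|u\|_{C^n}^{|\alpha|/n}\qquad(|\alpha|\le n).
\end{equation}
So, after replacing $\eps$ by a smaller number in $(0,1)$,
\begin{equation}\label{alld}
|\partial^\alpha\zeta|+|\partial^\alpha U|\le C_\alpha\jx^{-1-\eps}\quad\text{for all }\alpha.
\end{equation}

Define the source terms $F,f,h$ by
\begin{equation}\label{lin}
\Delta_{x,y}\va=F,\qquad \partial_y\va(\cdot,0)+\partial_1\zeta=f,\qquad -\partial_1\psi-\Delta\zeta=h.
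\end{equation}
Outside a compact set, \eqref{e1} and \eqref{e2} say that the field $M\nabla_{x,y}\va$ is divergence free and has
vertical component $-\partial_1\zeta$ on $y=0$, where
$$
M=\begin{pmatrix}(\partial_y\rho)\,\mathrm{Id}&-\nabla\rho\\
-(\nabla\rho)^T&(1+|\nabla\rho|^2)/\partial_y\rho\end{pmatrix}.
$$
Set $X=(X',X_3)=(\mathrm{Id}-M)\nabla_{x,y}\va$. Then $X$ and $F$ are supported in $\mathcal S$ and
\begin{equation}\label{Ff}
F=\cn_{x,y}X+F_0,\qquad f=X_3(\cdot,0)+f_0,\qquad |X|\le C(|\zeta|+|\nabla\zeta|)|U|.
\end{equation}
Moreover, by \eqref{CSZ} and \eqref{defN},
\begin{equation}\label{h}
h=\mez J^2(\partial_y\va(\cdot,0))^2-\mez|\nabla\psi|^2+\cn Y+h_0,\qquad Y=\Big(\frac1J-1\Big)\nabla\zeta.
\end{equation}
Here $F_0,f_0,h_0$ are smooth with compact support.

Denote by $\W^s$ the space of smooth functions $u$, on $\xR^2$ or on $\mathcal S$, such that
$\jx^s\partial^\alpha u\in L^2$ for all $\alpha$. By \eqref{alld}, $\zeta$ and $U$ belong to $\W^0$.

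\begin{lemm}\label{L:Hardy}
If $s\ge1$ and $u\in L^2(\xR^2)$, then $\|\jx^{s-1}u\|_{L^2}\le2\|\jx^s\partial_1u\|_{L^2}$.
\end{lemm}
\begin{proof}
Assume that the right-hand side is finite. We use the multiplier $x_1w\partial_1u$, with
$w=\min\{\jx,r\}^{2s-2}$. Since $x_1\partial_1w\ge0$,
$$
\int w|u|^2\le\int\partial_1(x_1w)|u|^2=-2\RE\int x_1w\,\overline u\,\partial_1u.
$$
Apply the Cauchy--Schwarz inequality and let $r\to\infty$.
\end{proof}

\begin{lemm}\label{L:gain}
If $U\in\W^t$ with $t\ge0$, then $\zeta\in\W^{t-1}$ and $F,f,h\in\W^{t+1+\eps}$.
\end{lemm}
\begin{proof}
For $F$ and $f$ this follows from \eqref{alld} and the definition of $X$. Then $\partial_1\zeta\in\W^t$ by
\eqref{lin}. Hence $\zeta\in\W^{t-1}$, by Lemma~\ref{L:Hardy} if $t\ge1$ and by \eqref{alld} otherwise.
Since all derivatives of $1/J-1$ are $O(\jx^{-2-2\eps})$, the claim for $h$ follows from \eqref{h}.
\end{proof}

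\subsection{The identity}

Hats denote Fourier transforms in $x$. We set
$$
k=|\xi|,\qquad D=k^3-\xi_1^2.
$$
On $\Gamma$ one has $k\le1$ and $\xi\cdot\nabla D=k^3\ne0$. Notice that $\cosh(kz)$ and $k^{-1}\sinh(kz)$ are
entire functions of $\xi$.

\begin{prop}\label{P:main}
Set $\gamma=\hat f-\int_{-H}^0e^{kz}\hat F(\cdot,z)\,dz$ and
$$
\Lambda=k^2\hat f-i\xi_1\hat h-\int_{-H}^0\Big(k^2\cosh(kz)+\xi_1^2\,\frac{\sinh(kz)}{k}\Big)\hat F(\cdot,z)\,dz.
$$
There is $A\in L^2_{loc}(\xR^2\setminus\{0\})$ such that, for $\xi\ne0$ and $y\le0$,
\begin{equation}\label{rep}
\hat\va(\cdot,y)=e^{ky}A+\int_{-H}^y\frac{\sinh k(y-z)}{k}\hat F(\cdot,z)\,dz,\qquad DA=\Lambda.
\end{equation}
The function $\Lambda$ vanishes on $\Gamma$, which means that
\begin{equation}\label{main}
i\xi_1\hat h=k^2\gamma\quad\text{on }\Gamma.
\end{equation}
For $k\ge2$ one also has
\begin{equation}\label{high}
\hat\va(\cdot,y)=e^{ky}\,\frac{k^2\gamma-i\xi_1\hat h}{D}
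+\int_{-H}^0\frac{e^{k(y+z)}-e^{-k|y-z|}}{2k}\hat F(\cdot,z)\,dz.
\end{equation}
\end{prop}
\begin{proof}
We have $(\partial_y^2-k^2)\hat\va=\hat F$. By \eqref{decay}, $\nabla\va(\cdot,y)$ is bounded in $L^2(\xR^2)$,
which rules out the solution $e^{-ky}$ for $y\le-H$. This gives the first formula in \eqref{rep}.
Eliminating $\zeta$ from \eqref{lin}, we get
$$
k^2\partial_y\hat\va(\cdot,0)-\xi_1^2\hat\va(\cdot,0)=k^2\hat f-i\xi_1\hat h,
$$
that is $DA=\Lambda$. By Lemma~\ref{L:gain} the sources are integrable, so $\Lambda$ is continuous. Since $1/D$ is
not square integrable near any point of $\Gamma$, $\Lambda$ vanishes on $\Gamma$. Finally,
\eqref{main} and \eqref{high} follow from
$$
\Lambda=k^2\gamma-i\xi_1\hat h+D\int_{-H}^0\frac{\sinh(kz)}{k}\hat F(\cdot,z)\,dz. \qedhere
$$
\end{proof}

\section{Observation at infinity}\label{S:4}

The aim of this section is the following result.

\begin{prop}\label{P:rapid}
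One has $U\in\W^s$ for every $s$.
\end{prop}

\subsection{Division by the symbol}

\begin{lemm}\label{L:div}
Let $\ell$ be a smooth real function on an open set $O\subset\xR^2$, with $\nabla\ell\ne0$ where $\ell=0$. Let
$O''\Subset O'\Subset O$ and $s\ge1$. For all $v\in L^2_{loc}(O)$,
$$
\|v\|_{H^{s-1}(O'')}\le C\|\ell v\|_{H^s(O')}.
$$
The constant is uniform under small smooth perturbations of $\ell$.
\end{lemm}
\begin{proof}
Use a partition of unity. There is nothing to prove where $\ell\ne0$. Near a zero, take $\ell$ as the first
coordinate. After a Fourier transform, the estimate is Lemma~\ref{L:Hardy}.
\end{proof}

To work near $\xi=0$, where $\Gamma$ is singular, we introduce for $s\ge0$ the space $\K^s$ of functions $v$,
defined in a punctured neighborhood of the origin, such that
$$
\|v(\lambda\,\cdot)\|_{H^s(\{1/2<k<2\})}=O(\lambda^{s-1})\quad\text{as }\lambda\to0.
$$
Any other annulus gives the same space. It is stable under multiplication by functions satisfying
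$\partial^\alpha\mu=O(k^{-|\alpha|})$, and it contains the smooth homogeneous functions of degree at least $s-1$.
If $s>1$, its elements are $O(k^{s-1})$.

\begin{lemm}\label{L:K}
$i)$ If $v\in\K^s$ and $0\le t<s$, then $v$ is of class $H^t$ near the origin.

$ii)$ If $s>1$ is not an integer, a function of class $H^s$ near the origin is the sum of a polynomial and
an element of $\K^s$.

$iii)$ If $s\ge1$, $v\in L^2_{loc}(\xR^2\setminus\{0\})$ and $Dv\in k^{3/2}\K^s$, then $v\in\K^{s-1}$.
\end{lemm}
\begin{proof}
$i)$ The dyadic piece of $v$ supported in $k\sim\lambda$ has $H^t$ norm $O(\lambda^{s-t})$, which is summable.

$ii)$ The seminorm of order $s$ of $v(\lambda\,\cdot)$ on the disc $\{k<2\}$ is $O(\lambda^{s-1})$. By the Poincar\'e
inequality there is a polynomial $p_\lambda$ of degree less than $s$ such that $(v-p_\lambda)(\lambda\,\cdot)$ is
$O(\lambda^{s-1})$ in $H^s(\{k<2\})$. The coefficients of degree $j$ of $p_\lambda-p_{\lambda/2}$ are therefore
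$O(\lambda^{s-1-j})$. We sum over dyadic $\lambda$. For $j<s-1$, the coefficients of $p_\lambda$ converge, with an error
$O(\lambda^{s-1-j})$. For $j>s-1$, they are themselves $O(\lambda^{s-1-j})$. The limits define the required polynomial.

$iii)$ Write $D(\lambda\xi)=\lambda^2\ell_+\ell_-$ with $\ell_\pm=\lambda^{1/2}k^{3/2}\pm\xi_1$, and set
$v_\lambda=v(\lambda\,\cdot)$. On any fixed annulus, $\ell_+\ell_-v_\lambda$ is $O(\lambda^{s-3/2})$ in $H^s$. Since $\ell_\pm$
tends to $\pm\xi_1$, Lemma~\ref{L:div} shows that $\ell_+v_\lambda$ and $\ell_-v_\lambda$ are $O(\lambda^{s-3/2})$ in $H^{s-1}$.
As $\ell_++\ell_-=2\lambda^{1/2}k^{3/2}$, we conclude that $v_\lambda$ is $O(\lambda^{s-2})$ in $H^{s-1}$.
\end{proof}

\subsection{The asymptotic profile}

\begin{lemm}\label{L:profile}
Assume that $m=\sup\{t:U\in\W^t\}$ is finite. Then $m$ is an integer and $m\ge2$. Moreover there are
$\delta>0$ and a nonzero real function $b\in C^\infty(\xR^2\setminus\{0\})$, homogeneous of degree $-m-1$, such that
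\begin{equation}\label{profile}
\int_{|x|>1}|x|^{2m+2\delta}\Big(|\nabla\psi|^2+\big(\partial_y\va(x,0)-b(x)\big)^2\Big)dx<+\infty.
\end{equation}
\end{lemm}
\begin{proof}
{\em First step: expansion of $A$.} Fix a non-integer $s\in(m+1,m+1+\eps)$. By Lemma~\ref{L:gain},
$F,f,h\in\W^s$. Hence $\Lambda=\xi_1\Lambda_1+\xi_2\Lambda_2$ with $\Lambda_j\in H^s_{loc}(\xR^2)$. By
Lemma~\ref{L:K} there is a polynomial $\Pi$ such that $\Lambda-\Pi\in k\K^s$. Since $\Lambda$ vanishes on $\Gamma$, we have
$\Pi=O(k^s)$ on $\Gamma$.

Let $\mathscr R$ be the ring of functions which are polynomial in $\xi_1,\xi_2,k$. Using repeatedly
$\xi_1^2=k^3-D$ and $\xi_2^2=k^2-k^3+D$, we write
\begin{equation}\label{euclid}
\Pi=DQ+\Pi',\qquad Q\in\mathscr R,\qquad
\Pi'=\sum_{\alpha,\beta\in\{0,1\}}\xi_1^\alpha\xi_2^\beta\pi_{\alpha\beta}(k),
\end{equation}
where the $\pi_{\alpha\beta}$ are polynomials. The curve $\Gamma$ is invariant under $\xi_1\mapsto-\xi_1$ and under
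$\xi_2\mapsto-\xi_2$, so each of the four terms of $\Pi'$ is $O(k^s)$ on $\Gamma$. There one has $|\xi_1|=k^{3/2}$ and
$|\xi_2|=k\sqrt{1-k}$. Thus every monomial $\xi_1^\alpha\xi_2^\beta k^j$ of $\Pi'$ satisfies $\frac32\alpha+\beta+j\ge s$,
and has degree at least $s-1/2$. It follows that $Dk(A-Q)\in k^{3/2}\K^s$. Lemma~\ref{L:K} now gives
$$
k(A-Q)\in\K^{s-1}.
$$
Also, $A\in H^{s-1}_{loc}(\xR^2\setminus\{0\})$ by Lemma~\ref{L:div}.

{\em Second step: expansion of $U$.} Let $\omega\in C_0^\infty(\xR^2)$ be radial and equal to $1$ for $k\le2$. By
\eqref{rep}, $\hat U-(i\xi,k)e^{ky}A$ belongs to $H^s_{loc}(\xR^2)$. By \eqref{high}, $(1-\omega)\hat U$ is obtained from
$\hat F,\hat f,\hat h$ through smooth multipliers whose derivatives have polynomial growth. Therefore, for
$0\le t<s-1$ and all $\alpha$, uniformly in $y\in[-H,0]$,
\begin{equation}\label{expU}
\xi^\alpha\big(\hat U-\omega\,(i\xi,k)e^{ky}Q\big)\in H^t(\xR^2).
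\end{equation}
If $Q\ne0$, let $Q_0$ be its homogeneous part of lowest degree and denote this degree by $n-2$, so that $n\ge2$.
Then $(i\xi,k)e^{ky}Q$ belongs to $\K^n$ and differs from $(i\xi,k)Q_0$ by an element of $\K^{n+1}$.

Suppose that $Q=0$ or $n>m$. By \eqref{expU} and Lemma~\ref{L:K}, there is $t\in(m,s-1)$ such that
$\jx^t\partial_x^\alpha U\in L^2$ for all $\alpha$. The equation $\partial_y^2\va=F-\Delta\va$ takes care of the vertical
derivatives. So $U\in\W^t$, contrary to the definition of $m$.

Hence $n\le m<s-1/2$. Comparing the terms of degree $n$ in \eqref{euclid}, we see that $\xi_1^2Q_0$ is a polynomial
in $\xi$. Since $Q_0=p+kq$ with $p,q$ polynomials in $\xi$, and since $k$ is not a rational function, $Q_0$ is a polynomial
in $\xi$ while $kQ_0$ is not. Let $b$ be the restriction to $x\ne0$ of the inverse Fourier transform of $kQ_0$. It is
smooth, homogeneous of degree $-n-1$ and nonzero. For $|x|>1$, the inverse Fourier transform of
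$\omega\,(i\xi,k)Q_0$ equals $(0,0,b)$ up to a rapidly decreasing function. Thus \eqref{expU} gives, uniformly in $y$,
$$
\jx^t\big(U(\cdot,y)-(0,0,b)\big)\in L^2(\{|x|>1\})\quad\text{for }t<\min\{s-1,n+1\}.
$$
A nonzero homogeneous function of degree $-n-1$ does not belong to $\jx^{-n}L^2(\{|x|>1\})$. So $b$ is real,
$m=n$, and \eqref{profile} holds.
\end{proof}

\subsection{The boundary term}

\begin{proof}[Proof of Proposition~\ref{P:rapid}]
Assume that $m$ is finite. We expand both sides of \eqref{main} as $\xi\to0$. Recall that if $\jx^tu\in L^1$,
then $\hat u$ equals a polynomial up to $O(k^t)$. We know that $U\in\W^t$ and $\zeta\in\W^{t-1}$ for all $t<m$.

{\em First computation.} By \eqref{Ff} and an integration by parts in $z$,
$$
\gamma=\hat f_0-\int_{-H}^0e^{kz}\hat F_0\,dz+\int_{-H}^0e^{kz}\big(k\hat X_3-i\xi\cdot\hat X'\big)\,dz.
$$
Moreover $\jx^tX\in L^1(\mathcal S)$ for all $t<2m-1$. Hence
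\begin{equation}\label{c1}
\gamma\in\mathscr R+O(k^{2m-1/4}).
\end{equation}

{\em Second computation.} Since $|Y|\le C\jx^{-1-\eps}|\nabla\zeta|^2$, we have $\jx^{2m-1}Y\in L^1$. By \eqref{h},
\eqref{profile} and the Cauchy--Schwarz inequality,
$$
h=\mez b^2\,\mathbf 1_{|x|>1}+\cn Y+h_1\quad\text{with}\quad\jx^{2m}h_1\in L^1.
$$
The last two terms contribute to $\hat h$ a polynomial plus $O(k^{2m})$. In the first one, $b^2$ is homogeneous of
degree $-2m-2$, so we may subtract from $e^{-ix\cdot\xi}$ its Taylor polynomial of degree $2m-1$. The difference is
$O((k|x|)^{2m-1})$ for $|x|>1/k$, and equals $(-ix\cdot\xi)^{2m}/(2m)!+O((k|x|)^{2m+1})$ for $|x|<1/k$. Both
error terms contribute $O(k^{2m})$. We obtain, for some polynomial $P$,
\begin{equation}\label{c2}
\hat h(\xi)=P(\xi)+\frac{(-1)^m}{2\,(2m)!}\log\frac1k\int_{\mathbb S^1}(\xi\cdot\theta)^{2m}b(\theta)^2\,d\theta+O(k^{2m}).
\end{equation}

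{\em Conclusion.} For small $\tau>0$, the point $\xi=(\tau^3,\tau^2\sqrt{1-\tau^2})$ belongs to $\Gamma$, with $k=\tau^2$.
At this point \eqref{main} reads $\hat h+i\tau\gamma=0$. The elements of $\mathscr R$ become analytic functions of
$\tau$. By \eqref{c1} and \eqref{c2}, there is a function $\Psi$, analytic near $0$, such that
$$
\Psi(\tau)+\frac{(-1)^m}{(2m)!}\,\tau^{4m}\log\frac1\tau\int_{\mathbb S^1}\theta_2^{2m}b(\theta)^2\,d\theta=O(\tau^{4m}).
$$
In particular $\Psi=o(\tau^{4m-1})$, so $\Psi=O(\tau^{4m})$ by analyticity. Consequently the integral over $\mathbb S^1$
vanishes. The change of variables $\theta=(x_1,\pm1)/\sqrt{1+x_1^2}$ shows that this integral is $\mathscr B$, which proves
\eqref{obs}. By homogeneity and continuity $b=0$, in contradiction with Lemma~\ref{L:profile}.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S:5}

By Proposition~\ref{P:rapid} and Lemma~\ref{L:gain}, after subtracting a constant from $\phi$ and $\va$, all derivatives
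of $\zeta$ and $\va$ are rapidly decreasing on $\mathcal S$. Both $\hat\va(\cdot,-H)$ and
$k\hat\va(\cdot,-H)=\partial_y\hat\va(\cdot,-H)$ are then smooth. The product of $k$ and a nonzero polynomial is never a
polynomial, so by Taylor's formula
\begin{equation}\label{flat}
\hat\va(\cdot,-H)=e^{-kH}A\quad\text{vanishes to infinite order at }\xi=0.
\end{equation}
We will prove that this function is analytic, by estimating
$$
\nu(N)=\sup_{\mathcal S}|x|^N|\va|\qquad(N\ge0).
$$
The nonlinear terms almost double the order of decay. The point is to invert the linear part with a loss
$\kappa^N$ in which $\kappa<2$.

\subsection{Weighted estimates}

\begin{lemm}\label{L:Poisson}
For every $\kappa>1$ there is $C>0$ with the following property. Let $u$ be a Schwartz function on $\xR^2$,
orthogonal to all polynomials, and let $\tilde u$ be its Poisson extension to the lower half-space. Then, for all $N\in\xN$,
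$$
\sup_{z<0}\,|(x,z)|^N|\tilde u(x,z)|\le C\kappa^N\sup\,(1+|x|)^{N+3}|u(x)|.
$$
\end{lemm}
\begin{proof}
Set $r=|(x,z)|$. For $r\le1$ we use $|\tilde u|\le\sup|u|$. Let $r\ge1$ and $t=|x'|/r$. For $t<1$, the Poisson kernel
has the Gegenbauer expansion
$$
P(x')=\frac{|z|}{2\pi(|x-x'|^2+z^2)^{3/2}}=\frac{|z|}{2\pi r^3}\sum_{n\ge0}C_n^{3/2}\Big(\frac{x\cdot x'}{r|x'|}\Big)t^n.
$$
The term of index $n$ is a polynomial in $x'$, and $|C_n^{3/2}|\le(n+1)^2$ on $[-1,1]$. If $P_N$ is the sum of the terms
with $n<N$, then $\tilde u(x,z)=\int(P-P_N)u\,dx'$. For $t\le1/\kappa$ we have $|P-P_N|\le C(N+1)^2t^N$. For $t>1/\kappa$
we have $|P_N|\le(N+1)^3(\kappa t)^N$ and $P\le(\kappa t)^NP$. Since $\int P=1$, we get the result with an additional
factor $(N+1)^3$, which is absorbed by starting from a smaller $\kappa$.
\end{proof}

We measure the sources by means of the rapidly decreasing function
$$
E(x)=\sum_{|\alpha|\le3}\Big(\sup_y|\partial_x^\alpha F(x,y)|+|\partial^\alpha f(x)|+|\partial^\alpha h(x)|\Big).
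$$

\begin{defi}
A sequence $(c_N)_{N\in\xN}$ is controlled if, for every $\kappa>1$, there are constants $C,L,a$ such that
\begin{equation}\label{control}
c_N\le C\int\big(\kappa|x|+L(N+1)\big)^N\jx^aE(x)\,dx\quad\text{for all }N.
\end{equation}
A function $v(\xi)$ is controlled on a set, in the direction of a unit vector $\theta$, if the sequence of the suprema
of $|\partial_\theta^Nv|$ on this set is controlled.
\end{defi}

We will use three rules.
\begin{itemize}
\item[(R1)] If $(c_N)$ is controlled, so are $((N+1)c_N)$ and $(c_{N+1})$.
\item[(R2)] Suppose that $s\mapsto\mu(\xi+s\theta)$ is holomorphic and bounded by $C$ for $|s|<r$. Then
$|\partial_\theta^j\mu(\xi)|\le C(N/r)^j$ for $j\le N$. By the Leibniz and binomial formulas, multiplication by $\mu$
preserves a bound \eqref{control} for the derivatives at $\xi$, with $L$ replaced by $L+1/r$.
\item[(R3)] If $v$ is smooth on an interval containing $s_0$ and $w=(s-s_0)v$, then $\sup|v^{(N)}|\le\sup|w^{(N+1)}|$,
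because $v(s)=\int_0^1w'(s_0+t(s-s_0))\,dt$.
\end{itemize}

\begin{prop}\label{P:control}
For $j=1,2$, the sequence
$\sup\{\langle\xi\rangle^3|\partial_{\xi_j}^N\hat\va(\xi,y)|:\xi\in\xR^2,\ -H\le y\le0\}$ is controlled.
\end{prop}
\begin{proof}
If $v$ is one of $\hat F(\cdot,z),\hat f,\hat h$, then for every unit vector $\theta$
$$
\langle\xi\rangle^3|\partial_\theta^Nv|\le C(N+1)^3\int(1+|x|)^NE\,dx.
$$

{\em High frequencies.} The multipliers in \eqref{high} are holomorphic and uniformly bounded on complex balls of
fixed radius centered at the real points with $k\ge2$. So (R2) gives the result in this region.

For $k\le2$, (R2) shows that the integral in \eqref{rep} is controlled. It also shows that $\Lambda$ is controlled on
bounded sets, uniformly in the direction. Since $e^{ky}A=\cosh(ky)A+k^{-1}\sinh(ky)\,kA$, it remains to control
$A$ and $kA$.

{\em Medium frequencies: $1/4\le k\le2$.} Here $k$ is analytic, so we only consider $A=\Lambda/D$. Fix $\kappa>1$. By
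compactness it suffices to prove \eqref{control} near each point $\xi^0$. If $\xi^0\notin\Gamma$ we use (R2).

Let $\xi^0\in\Gamma$ and let $\tau>0$ be small. Consider the unit vectors $\theta$ making an angle at least $\tau$ with the
tangent line to $\Gamma$ at $\xi^0$. For these, $|\partial_\theta D(\xi^0)|$ is bounded from below. So there are $r>0$ and a
neighborhood of $\xi^0$ such that, for $\xi$ in this neighborhood,
$$
D(\xi+s\theta)=(s-s_0)e(s),
$$
where $s_0\in(-r,r)$ and $1/e$ is holomorphic and uniformly bounded for $|s|<r$. By (R1)--(R3),
$|\partial_\theta^NA(\xi)|$ satisfies \eqref{control} with $\sqrt\kappa$ in place of $\kappa$, uniformly for such $\xi$ and $\theta$.

To reach the other directions we use the Remez inequality \cite[Section 5.1]{BE}: there is an absolute constant $C_0$
such that, if a trigonometric polynomial of degree at most $N$ is bounded by $1$ on $[0,2\pi)$ outside a set of measure
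$\beta\le\pi/2$, then it is bounded by $e^{C_0\beta N}$ everywhere. For fixed $\xi$, the function
$\theta\mapsto\partial_\theta^NA(\xi)$ is a trigonometric polynomial of degree at most $N$, and the excluded directions have
measure $4\tau$. We conclude by choosing $\tau$ such that $e^{4C_0\tau}\le\sqrt\kappa$.

{\em Low frequencies: $k\le1/4$.} Define the Schwartz function $u$ by $\hat u=e^{-k^2}\Lambda$. By \eqref{flat} and
$\Lambda=DA$, it is orthogonal to all polynomials. It is obtained from the sources by convolution with kernels whose
Fourier transforms are entire and have Gaussian decay in tubes. Shifting contours, we find
$$
|u(x)|\le C\int e^{-|x-x'|}E(x')\,dx'.
$$
Since $(t+r)^Ne^{-r}\le(t+N)^N$ for $t,r\ge0$, the sequence $\sup(1+|x|)^N|u|$ is controlled. By
Lemma~\ref{L:Poisson}, applied with $N$ and $N+4$,
$$
\big|\partial_{\xi_j}^N(e^{kz}\hat u)\big|\le\int|x|^N|\tilde u(x,z)|\,dx\le\frac{c_N}{1+z^2}\qquad(z<0),
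$$
where $(c_N)$ is controlled. Multiply by $e^{\mu z}$ and integrate in $z$. This shows that $\hat u/(k+\mu)$ is controlled in
both coordinate directions, uniformly for $\RE\mu\ge0$. Writing $k\hat u=k^2\cdot\hat u/k$, we conclude that
\begin{equation}\label{list}
\hat u,\quad k\hat u,\quad k^2\hat u,\quad\frac{\hat u}{k+\mu}\quad(\RE\mu\ge0)
\end{equation}
are uniformly controlled on $[-1,1]^2\setminus\{0\}$.

Let $l\in\{0,1\}$ and $v=e^{-k^2}k^lA$. This function is smooth for $\xi\ne0$ and satisfies $Dv=k^l\hat u$. We factor $D$ in two ways.

First fix $\xi_2$ with $0<|\xi_2|\le1/4$. The cubic polynomial $D=k^3-k^2+\xi_2^2$ in $k$ has three real roots
$-1<k_1<0<k_2<k_3<1$. For $i=2,3$ one has $k^2-k_i^2=\xi_1^2-k_i^3$. Therefore
\begin{equation}\label{fac1}
(\xi_1^2-k_2^3)(\xi_1^2-k_3^3)\,v=\frac{k^l(k+k_2)(k+k_3)}{k-k_1}\,\hat u.
\end{equation}
Next fix $\xi_1$ with $0<|\xi_1|\le1/4$ and set $k_0=|\xi_1|^{2/3}$. Then $D=k^3-k_0^3$ and
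\begin{equation}\label{fac2}
\big(\xi_2^2-(k_0^2-k_0^3)\big)\,v=\frac{k^l(k+k_0)}{(k+k_0e^{i\pi/3})(k+k_0e^{-i\pi/3})}\,\hat u.
\end{equation}
By partial fractions, the right-hand sides of \eqref{fac1} and \eqref{fac2} are linear combinations of the functions
\eqref{list}. The coefficients and the numbers $\mu$ depend only on the frozen variable, and the coefficients are bounded
(in \eqref{fac2}, by homogeneity, they are constant multiples of $1$ or $k_0$). On the left-hand sides, $v$ is multiplied
by a monic polynomial in the free variable whose roots all lie in $[-1,1]$. We apply (R3) on $[-1,1]$, four times to
\eqref{fac1} and twice to \eqref{fac2}, and then (R1). This shows that $v$ is controlled in both coordinate directions on
$\{k\le1/4,\ \xi_1\xi_2\ne0\}$. By (R2), so are $A$, $kA$ and $\hat\va$. Since $\hat\va$ is smooth, its bounds extend to the axes.
\end{proof}

\subsection{Conclusion}

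Set $q=7/4$ and $\mathfrak m(r)=\sup\{|\va(x,y)|:|x|\ge r,\ -H\le y\le0\}$. We claim that
\begin{equation}\label{quad}
E(x)\le C\,\mathfrak m(|x|)^q\quad\text{for large }|x|.
\end{equation}
Let $\delta>0$ be small. Apply \eqref{interp}, with $n$ large, on a unit cube which contains $(x,y)$ and lies in
$\mathcal S\cap\{|x'|\ge|x|\}$. This gives $|\partial^\alpha\va(x,y)|\le C_\alpha\mathfrak m(|x|)^{1-\delta}$. By \eqref{lin} and
\eqref{Ff}, $|\partial_1\zeta|\le C|U(\cdot,0)|$ for large $|x|$, and hence
$$
|\partial_1\zeta|\le C\,\mathfrak m(|x|)^{(1-\delta)^2}|\partial_1\zeta|^\delta.
$$
Integrate along a half-line parallel to the $x_1$-axis, issued from $x$, on which $|x'|\ge|x|$. Since $\partial_1\zeta$ is
rapidly decreasing, we get $|\zeta(x)|\le C\mathfrak m(|x|)^{(1-\delta)^2}$. By \eqref{interp} again,
$|\partial^\alpha\zeta(x)|\le C_\alpha\mathfrak m(|x|)^{(1-\delta)^3}$. For large $|x|$ the sources are at least quadratic in
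$\zeta$, $\va$ and their derivatives. So \eqref{quad} holds as soon as $2(1-\delta)^3\ge q$.

We now use Proposition~\ref{P:control} with $\kappa$ such that $\sqrt2\,\kappa<3/2$. By Fourier inversion and
$|x|\le\sqrt2\max\{|x_1|,|x_2|\}$, for all integers $N\ge1$,
$$
\nu(N)\le C\,2^{N/2}\int\big(\kappa|x|+L(N+1)\big)^N\jx^aE(x)\,dx.
$$
Split the integral at $|x|=L'N$, with $L'$ large. Using \eqref{quad} and $\sup_rr^t\mathfrak m(r)=\nu(t)$, we obtain
\begin{equation}\label{rec}
\nu(N)\le C_1\Big(\frac32\Big)^N\nu(t_N)^q+(C_1N)^N,\qquad t_N=\frac{N+a+3}{q}.
\end{equation}
Set $N_*=(a+3)/(q-1)$, so that $q(t_N-N_*)=N-N_*$. Fix an integer $N_1>N_*+1$ such that, for $N\ge N_1$,
$$
N_*+2\le t_N\le\frac35N-1,\qquad C_1\Big(\frac32\Big)^N\Big(\frac35\Big)^{N-N_*}\le\mez.
$$
Then choose $L_1\ge1$ so large that $(C_1N)^N\le\mez(L_1N)^{N-N_*}$ for $N\ge N_1$, and that
\begin{equation}\label{final}
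\nu(N)\le(L_1N)^{N-N_*}
\end{equation}
for the integers $N\in[N_*+1,N_1]$. We prove \eqref{final} for $N>N_1$ by induction. The function $\nu$ is
logarithmically convex, so the induction hypothesis at the two integers surrounding $t_N$ gives
$\nu(t_N)\le(3L_1N/5)^{t_N-N_*}$. Inserting this in \eqref{rec}, we obtain \eqref{final}.

By \eqref{final}, $\va$ decays exponentially on $\mathcal S$. Hence $\hat\va(\cdot,-H)$ is real analytic on $\xR^2$, and
\eqref{flat} implies that $A=0$. By \eqref{rep}, $\nabla_{x,y}\phi=0$ for $y<-H$. Since $\phi$ is harmonic and $\Omega_R$ is
connected, $\phi$ is constant. Then \eqref{e2} gives $\partial_1\eta=0$. Every point of $\{|x|>R\}$ is joined to infinity within
this set by a half-line parallel to the $x_1$-axis, so $\eta=0$. For a solitary wave, the last three sentences apply in the
whole fluid domain. This completes the proof of Theorem~\ref{T1}.

\begin{thebibliography}{99}\small

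\bibitem{AFM} M.~J. Ablowitz, A.~S. Fokas and Z.~H. Musslimani, On a new non-local formulation of water waves,
{\em J. Fluid Mech.} 562 (2006).

\bibitem{Agmon} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory,
{\em Ann. Scuola Norm. Sup. Pisa} (4) 2 (1975).

\bibitem{Alazard} T. Alazard, Boundary observability of gravity water waves,
{\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

\bibitem{BO} T.~B. Benjamin and P.~J. Olver, Hamiltonian structure, symmetries and conservation laws for water waves,
{\em J. Fluid Mech.} 125 (1982).

\bibitem{BE} P. Borwein and T. Erd\'elyi, {\em Polynomials and Polynomial Inequalities}, Springer, 1995.

\bibitem{BGW} B. Buffoni, M.~D. Groves and E. Wahl\'en, Fully localised three-dimensional gravity-capillary solitary
waves on water of infinite depth, {\em J. Math. Fluid Mech.} 24 (2022).

\bibitem{Craig} W. Craig, Non-existence of solitary water waves in three dimensions,
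{\em Phil. Trans. R. Soc. Lond. A} 360 (2002).

\bibitem{GMS} P. Germain, N. Masmoudi and J. Shatah, Global existence for capillary water waves,
{\em Comm. Pure Appl. Math.} 68 (2015).

\bibitem{GT} D. Gilbarg and N.~S. Trudinger, {\em Elliptic Partial Differential Equations of Second Order},
Springer, 2001.

\bibitem{Gravejat} P. Gravejat, A non-existence result for supersonic travelling waves in the Gross--Pitaevskii
equation, {\em Comm. Math. Phys.} 243 (2003).

\bibitem{GS} M.~D. Groves and S.-M. Sun, Fully localised solitary-wave solutions of the three-dimensional
gravity-capillary water-wave problem, {\em Arch. Ration. Mech. Anal.} 188 (2008).

\bibitem{HLTZ} T.-Y. Hsiao, Z. Liang, G. To and Y. Zhang, Existence of pure capillary solitary waves in constant
vorticity flows, arXiv:2602.01431.

\bibitem{Hur12} V.~M. Hur, No solitary waves exist on 2D deep water, {\em Nonlinearity} 25 (2012).

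\bibitem{Hur15} V.~M. Hur, Kinetic, potential and surface tension energies of solitary waves in deep water,
{\em J. Phys. A} 48 (2015).

\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru and M.~A. Taylor, No pure capillary solitary waves exist in 2D finite
depth, arXiv:2104.07845.

\bibitem{IT} M. Ifrim and D. Tataru, No solitary waves in 2D gravity and capillary waves in deep water,
{\em Nonlinearity} 33 (2020).

\bibitem{Lieberman} G.~M. Lieberman, {\em Oblique Derivative Problems for Elliptic Equations}, World Scientific, 2013.

\bibitem{LN} E. Lokharu and D. Nilsson, Nonexistence of fully localized three-dimensional solitary gravity waves,
arXiv:2612.05401.

\bibitem{Maris} M. Mari\c s, Nonexistence of supersonic traveling waves for nonlinear Schr\"odinger equations with
nonzero conditions at infinity, {\em SIAM J. Math. Anal.} 40 (2008).

\bibitem{Sawyer} E.~T. Sawyer, Unique continuation for Schr\"odinger operators in dimension three or less,
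{\em Ann. Inst. Fourier} 34 (1984).

\bibitem{Wheeler} M.~H. Wheeler, Integral and asymptotic properties of solitary waves in deep water,
arXiv:1604.01092.

\end{thebibliography}

\end{document}
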